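\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{rmrk}[thrm]{Remark}
\newcommand{\CH}{\mathbb{CH}^n}
\newcommand{\Om}{\Omega}
\newcommand{\vr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The isoperimetric inequality on K\"ahler manifolds]{The sharp isoperimetric inequality on asymptotically complex hyperbolic K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp isoperimetric inequality, valid for all volumes, on asymptotically complex hyperbolic K\"ahler manifolds with a lower Ricci bound and non-negative CR Yamabe constant at infinity. The best constant is the CR Yamabe constant, and the only extremals are the balls of complex hyperbolic space. The main step is a sharp Heintze--Karcher inequality for K\"ahler manifolds which requires only the Ricci bound.
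\end{abstract}

\maketitle

\section{Introduction}

Our purpose is threefold. We compute the isoperimetric deficit of large sets in an asymptotically complex hyperbolic K\"ahler manifold. We prove a sharp Heintze--Karcher inequality on K\"ahler manifolds with a lower Ricci bound. From these two results we obtain the best constant and the extremals in the isoperimetric inequality for sets of arbitrary volume. The theorem applies, in particular, to the Cheng--Yau metrics of strictly pseudoconvex domains with non-negative CR Yamabe constant.

Throughout, $n\geq2$ is the complex dimension. The complex hyperbolic space $\CH$ has holomorphic sectional curvature $-4$, hence $\Ric=-2(n+1)g$. For a set $\Om$ we write $A=A(\Om)$ for its perimeter and
\[
v=v(\Om)=2n\Vol(\Om).
\]
The mean curvature $H$ is the sum of the principal curvatures, and we let
\[
h(\tau)=\frac{2n-1}{\tau}+\tau .
\]
A ball of radius $R$ in $\CH$ has $v=|S^{2n-1}|\sinh^{2n}R$, $A=v\coth R$ and $H=h(\tanh R)$.

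Section 2 deals with large sets in the following class of manifolds. Let $M$ be the interior of a compact connected complex manifold with smooth strictly pseudoconvex boundary. A smooth defining function $\vr>0$ gives, near $\partial M$, a K\"ahler metric $g_\vr$ with components $-(\log\vr)_{j\bar k}$. In holomorphic coordinates, the function $\mathcal J=\vr^{n+1}\det(-(\log\vr)_{j\bar k})$ is smooth and positive up to the boundary. We call a smooth K\"ahler metric $g$ on $M$ \emph{asymptotically complex hyperbolic} (ACH) if, for some $\vr$,
\begin{equation}\label{e:ACH}
|g-g_\vr|_{g_\vr}=o(\vr),\qquad \partial\bar\partial\log\mathcal J=0\ \text{ on }\ T^{1,0}\partial M .
\end{equation}
The second condition says that $g_\vr$ is Einstein to one more order in the complex tangential directions. The complete K\"ahler--Einstein metric of a smooth bounded strictly pseudoconvex domain in $\mathbb C^n$ is ACH, with $\vr$ Fefferman's defining function, see \cite{CY}, \cite{F} and \cite{LM}.

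The boundary carries the contact form $\theta=i\partial\vr$, the Levi metric $\frac12d\theta(\cdot,J\cdot)$ on $\ker\theta$, and the volume form $dV_\theta=\theta\wedge(d\theta/2)^{n-1}/(n-1)!$. Let $W$ be the Webster scalar curvature, scaled so that $W=1$ when $\vr=1-|z|^2$. With $q=\frac{2n}{n-1}$, the CR Yamabe constant \cite{JL1} is
\begin{equation}\label{e:Y}
Y=\inf_{u\neq 0}\frac{\mathcal E(u)}{\norm{u}_q^2},\qquad
\mathcal E(u)=\int_{\partial M}\Bigl(\frac{|\nabla_bu|^2}{(n-1)^2}+Wu^2\Bigr)dV_\theta .
\end{equation}
By the theorem of Jerison and Lee \cite{JL2}, its value for the sphere is $Y_0=|S^{2n-1}|^{1/n}$. Theorem \ref{T:large} shows that, when $Y\geq0$, the least possible deficit $A-v$ is asymptotic to $\frac12Yv^{1-1/n}$ for large $v$.

In Section 3 we leave the ACH setting and prove the following inequality. Let $\tau_n=(2n-1)/(2\sqrt n)$, and note that $\tau_n>1$.

\begin{thrm}\label{T:HK}
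Let $\Om$ be a relatively compact open set with smooth boundary in a connected non-compact K\"ahler manifold with $\Ric\geq-2(n+1)g$. If $0<\tau\leq\tau_n$ and $H\geq h(\tau)$ on $\partial\Om$, then
\begin{equation}\label{e:HK}
2n\Vol(\Om)\leq\tau A(\Om).
\end{equation}
If equality holds, then $\tau=\tanh R<1$, and every component of $\Om$ is a geodesic ball of radius $R$ with the same volume as a ball of radius $R$ in $\CH$.
\end{thrm}

The Riemannian comparison of \cite{HK} gives no volume bound when $H$ is close to $2n$, the mean curvature of horospheres. Nor can one improve it along single geodesics, since the pointwise Laplacian comparison with complex space forms fails under a Ricci bound \cite{Liu}.

We use instead a divergence identity, similar in kind to the one by which Vassilev \cite{V} found the extremals of a Hardy--Sobolev inequality. There one changes the unknown so that the expected solution becomes a quadratic polynomial $\phi$. The equation then involves $\Delta\phi-c|\nabla\phi|^2/\phi$, and a divergence identity from \cite{GV}, in the tradition of Obata and \cite{JL2}, measures how far $\phi$ is from being quadratic. Here we solve $\Delta\psi=2n$ in $\Om$ with zero boundary values, as in the work of Reilly \cite{Re} and Ros \cite{Ro}. Then $\phi=e^{2\psi}$ satisfies
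\[
\Delta\phi-\frac{|\nabla\phi|^2}{\phi}=4n\phi ,
\]
and for a ball in $\CH$ it is the restriction of a Hermitian quadratic form on $\mathbb C^{n,1}$. The corresponding identity is \eqref{e:model}. As in \cite{Mu} and \cite{W}, the K\"ahler condition enters through a separate Bochner formula for the Hermitian part of the Hessian. The identity \eqref{e:model} proves \eqref{e:HK} only when $|\nabla\psi|$ is not too large on the boundary, and we have no such bound. We therefore deform it where the gradient is large, see Proposition \ref{P:div}.

Section 4 is devoted to the isoperimetric problem. For non-negative Ricci curvature, the sharp isoperimetric constant is determined by the geometry at infinity, see \cite{AFM} and \cite{B}. For conformally compact Einstein manifolds, the Yamabe constant at infinity controls the Cheeger constant \cite{HMR} and the volume of balls \cite{LQS}. In the K\"ahler case, Li and Wang \cite{LW} proposed that the CR Yamabe constant should play the same role for the bottom of the spectrum. The isoperimetric problem was open even in $\CH$, where it is the Gromov--Ros conjecture. After the partial result of Silini \cite{S}, it was settled recently by Kalaj, whose theorem covers all non-compact rank one symmetric spaces.

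\begin{thrm}[\cite{K}]\label{T:K}
Every set of finite volume in $\CH$ satisfies $A^2\geq v^2+Y_0\,v^{2-1/n}$, with equality only for geodesic balls.
\end{thrm}

As far as we know, no sharp inequality of this kind was available for any other Cheng--Yau metric, or under a Ricci bound. Our main result is the following.

\begin{thrm}\label{T:main}
Let $(M,g)$ be an ACH K\"ahler manifold with $\Ric\geq-2(n+1)g$ and $Y\geq0$. Then every set of finite volume satisfies
\begin{equation}\label{e:main}
A^2\ \geq\ v^2+Y\,v^{2-1/n}.
\end{equation}
On every such manifold the constant $Y$ is the best possible. Equality holds for a set of positive volume if and only if $M=\CH$ and the set is a geodesic ball, up to a null set.
\end{thrm}

The proof uses no symmetry of $M$ and is independent of \cite{K}. Together with \cite{JL2}, it gives Theorem \ref{T:K} as a special case.

Section 5 draws consequences for the Cheeger constant and the volume of geodesic balls, and shows that $Y=Y_0$ characterizes $\CH$.

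\section{Asymptotic behavior of large sets}

We begin with coordinates near $\partial M$. In this section lengths, gradients and measures refer to $g_\vr$, while $A$ and $v$ refer to $g$.

Let $\Phi=-\frac12\log\vr$, $X=\nabla\Phi$ and $w=\det(-\vr_{j\bar k})/\mathcal J$. By Cramer's rule, $X/\vr$ is smooth up to the boundary and
\[
1-|X|^2=\vr\,w .
\]
In particular $X/\vr$ is transversal to $\partial M$. The formula of Li and Luk \cite{LL} states that the Webster Ricci tensor of $\theta$ is the restriction of $-\partial\bar\partial\log\mathcal J-nw\,\partial\bar\partial\vr$ to $T^{1,0}\partial M$. Thus \eqref{e:ACH} gives $w=W$ on $\partial M$.

We label each orbit of $X$ by its end point $p\in\partial M$. Since $X\Phi=1-\vr w$, there is a function $t$ with $Xt=1$ such that $t-\Phi$ is smooth up to the boundary and vanishes there. In the coordinates $(p,t)$ we have $X=\partial_t$.

Let $\omega$ be the K\"ahler form of $g_\vr$ and $\beta=-d\Phi\circ J$. Then $\beta=\iota_X\omega$ and $d\beta=2\omega$, so $\mathcal L_X\beta=2\beta$ and $\beta(X)=0$. The form $e^{-2t}\beta$ is therefore invariant under the flow. It is smooth up to the boundary, where it restricts to $\theta$. Hence $\beta=e^{2t}\theta$ and $\omega=e^{2t}(dt\wedge\theta+\frac12d\theta)$. Consequently
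\begin{equation}\label{e:collar}
dV=e^{2nt}\,dt\,dV_\theta,\qquad 1-|X|^2=(W(p)+o(1))\,e^{-2t}.
\end{equation}
If $Z\in\ker\theta$ is regarded as a vector tangent to a level set of $t$, then $|Z|^2=\omega(Z,JZ)$ and $\ip ZX=Z(\Phi-t)$ give
\begin{equation}\label{e:Z}
|Z|=(1+o(1))\,e^t|Z|_\theta,\qquad |\ip ZX|\leq Ce^{-2t}|Z|_\theta .
\end{equation}
Finally, for every unit vector $\nu$,
\begin{equation}\label{e:excess}
2(1-\ip X\nu)=|\nu-X|^2+(W+o(1))\,e^{-2t}.
\end{equation}

\begin{thrm}\label{T:large}
Let $(M,g)$ be an ACH K\"ahler manifold.

a) For every smooth $u>0$ on $\partial M$ there are smooth bounded domains with $v\to\infty$ and $2(A-v)/v^{1-1/n}\to\mathcal E(u)/\norm u_q^2$.

b) If $Y\geq0$ and $\kappa<Y$, there is $v_1$ such that every set with $v_1\leq v<\infty$ satisfies $2(A-v)\geq\kappa\,v^{1-1/n}$.
\end{thrm}

\begin{proof}
a) Let $f=\frac1{n-1}\log u$, and take the complement of $\{t\geq a+f(p)\}$ with $a\to\infty$. Its outer normal is $\nu=X-\nabla f+O(e^{-2t})$, and $|\nabla f|^2=e^{-2t}(|\nabla_bf|^2+o(1))$. Since $\dv X=2n$, formulas \eqref{e:ACH}, \eqref{e:collar} and \eqref{e:excess} give
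\[
2(A-v)=e^{(2n-2)a}(\mathcal E(u)+o(1)),\qquad v=e^{2na}(\norm u_q^q+o(1)).
\]

b) By approximation we may assume that $\Om$ is bounded and open, with smooth boundary transversal to the level sets of $t$ used below. Put $\gamma=v^{1-1/n}$. We may also assume $2(A-v)\leq Y\gamma$.

We fix a small $\eta>0$, and then, in this order, large numbers $\ell$, $\Lambda$, $t_0$ and $v_1$. Constants $C$ depend only on $(M,g)$ and $\vr$. Terms $O(1)$ may depend on all the parameters except $v_1$, but not on $\Om$. They are smaller than $\eta\gamma$ once $v_1$ is large.

\emph{Step 1. The deficit.} Let $\Om'=\Om\cap\{t>t_0\}$ and $\Sigma=\partial\Om\cap\{t>t_0\}$, with outer normal $\nu$. Set
\[
V_2=\int_{\Om'}e^{-2t},\qquad A_2=\int_\Sigma e^{-2t},\qquad N=\int_\Sigma|\nu-X|^2 .
\]
Splitting the first integral at $e^{2nt}=v$ shows that $V_2\leq C\gamma$. For smooth $\varphi=\varphi(p)$, the divergence theorem gives
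\begin{equation}\label{e:flux}
\int_\Sigma\varphi\,e^{-2t}\ip X\nu=(2n-2)\int_{\Om'}\varphi\,e^{-2t}+O(1).
\end{equation}
With $\varphi=1$ and \eqref{e:excess}, this yields $A_2\leq C\gamma+Ce^{-2t_0}N$. From $\dv X=2n$, \eqref{e:ACH} and \eqref{e:excess} we obtain
\[
2(A-v)\geq N+\int_\Sigma We^{-2t}-C\eta\,(A_2+V_2)-O(1).
\]
These two inequalities imply $N+A_2\leq C\gamma$. Now define
\[
\mathsf e=|\nu-X|^2+\eta e^{-2t},\qquad \mathsf E=\int_\Sigma\mathsf e\leq C\gamma .
\]
Using \eqref{e:flux} with $\varphi=W$, we arrive at
\begin{equation}\label{e:deficit}
2(A-v)\geq\mathsf E+(2n-2)\int_{\Om'}We^{-2t}-C\eta\gamma .
\end{equation}

\emph{Step 2. Filling in.} Let $T(p)=\sup\{t:(p,t)\in\Om'\}$, with $T(p)=t_0$ if this set is empty. Let $\hat\Om=\{t_0<t<T(p)\}$ and $\hat u=e^{(n-1)T}$. On almost every line $\{p\}\times\mathbb R$, the set $\hat\Om\setminus\Om$ is either empty or lies below a point of $\Sigma$ at which $\ip X\nu<0$. The area formula gives
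\begin{equation}\label{e:gap}
2n\,|\hat\Om\setminus\Om|\leq\int_{\Sigma\cap\{\ip X\nu<0\}}|\ip X\nu|\leq\mathsf E .
\end{equation}
Therefore $|\norm{\hat u}_q^q-v|\leq C\gamma$, and \eqref{e:deficit} becomes
\begin{equation}\label{e:deficit2}
2(A-v)\geq\mathsf E+\int_{\partial M}W\hat u^2-C\eta\gamma .
\end{equation}

\emph{Step 3. Separation of scales.} Take an integer $\ell\geq\eta^{-2}$, and let $a_j=t_0+i\ell+j\ell^2$ for $j\geq0$. We can choose $i\in\{0,\dots,\ell-1\}$ so that the set where $T\in\bigcup_j[a_j,a_j+\ell)$ carries at most the fraction $1/\ell$ of $\int\hat u^q$. Define
\[
u_j(p)=(n-1)\int_{a_j}^{a_{j+1}}1_\Om(p,t)\,e^{(n-1)t}\,dt,
\]
and define $\hat u_j$ in the same way with $\hat\Om$ in place of $\Om$. Then $\sum\hat u_j\leq\hat u$. Moreover, $\hat u_j\geq(1-e^{-\ell})\hat u$ where $a_j+\ell\leq T<a_{j+1}$. Using H\"older's inequality on the exceptional set, we find
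\begin{equation}\label{e:scales}
\sum_j\norm{\hat u_j}_q^q\geq(1-C\eta)\,v,\qquad
0\leq\int\Bigl(\hat u^2-\sum_j\hat u_j^2\Bigr)\leq C\eta\gamma .
\end{equation}

\emph{Step 4. Smoothing.} Let $\Sigma_j=\Sigma\cap\{a_j<t<a_{j+1}\}$ and $\mathsf E_j=\int_{\Sigma_j}\mathsf e$. Let $Z$ be a smooth section of $\ker\theta$. By \eqref{e:collar},
\[
\int_{\partial M}u_j\dv_\theta Z=(n-1)\int_{\Sigma_j}e^{-(n+1)t}\ip Z\nu .
\]
By \eqref{e:Z} we have $|\ip Z\nu|\leq(1+\eta)e^t|Z|_\theta\sqrt{\mathsf e}$. The field $|Z|_\theta^2e^{-2nt}X$ is divergence free, so its flux through $\Sigma_j$ is at most $\norm Z_2^2$. Also $|1-\ip X\nu|\leq C\mathsf e/\eta$. With $c=(n-1)(1+\eta)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:pairing}
\Bigl(\int u_j\dv_\theta Z\Bigr)^2\leq c^2\,\mathsf E_j\Bigl(\norm Z_2^2+C\eta^{-1}e^{-2na_j}\norm Z_\infty^2\,\mathsf E_j\Bigr).
\end{equation}

Let $P_\delta$ be the heat semigroup of the sub-Laplacian on $\partial M$. The heat kernel estimates of \cite{JS} give $\norm{\nabla_bP_\delta f}_\infty\leq C\delta^{-1/2}\norm f_\infty$ for $0<\delta\leq1$. The function $G(\delta)=\norm{\nabla_bP_\delta u_j}_2^2$ is non-increasing, and it equals $-\int u_j\dv_\theta Z$ for $Z=\nabla_bP_{2\delta}u_j$. Since $0\leq u_j\leq e^{(n-1)a_{j+1}}$, inequality \eqref{e:pairing} yields
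\[
G(\delta)^2\leq c^2\mathsf E_j\,G(\delta)+C_1^2\,\mathsf E_j^2\,e^{-2a_j}\delta^{-1},\qquad C_1=C_1(\eta,\ell).
\]
Hence $G(\delta)\leq\mathsf E_j\,(c^2+C_1e^{-a_j}\delta^{-1/2})$.

Put $\delta_j=\Lambda e^{-2a_j}$ and $f_j=P_{\delta_j}u_j$. For large $\Lambda$ we get
\begin{equation}\label{e:grad}
\sum_j\frac{\norm{\nabla_bf_j}_2^2}{(n-1)^2}\leq(1+C\eta)\,\mathsf E .
\end{equation}
Below, $C_2$ denotes constants which depend on $\eta,\ell,\Lambda$, but not on $t_0$. By the spectral theorem,
\[
\norm{u_j-f_j}_2^2\leq2\int_0^{\delta_j}G\leq C_2e^{-2a_j}\mathsf E_j .
\]
Estimating the squared $L^2$ norm by the product of the $L^1$ and $L^\infty$ norms, we also have
\[
\norm{u_j-\hat u_j}_2^2\leq C_2e^{-2a_j}\,\bigl|(\hat\Om\setminus\Om)\cap\{a_j<t<a_{j+1}\}\bigr| .
\]
Since $|f_j-\hat u_j|^{q-2}\leq C_2e^{2a_j}$, summation and \eqref{e:gap} give
\begin{equation}\label{e:close}
\sum_j\norm{f_j-\hat u_j}_2^2\leq C_2e^{-2t_0}\gamma,\qquad \sum_j\norm{f_j-\hat u_j}_q^q\leq C_2\gamma .
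\end{equation}

\emph{Step 5. Conclusion.} Choose $t_0$ so that $C_2e^{-2t_0}\leq\eta^2$, and then $v_1$ so that $C_2\gamma\leq\eta^qv$. We combine \eqref{e:deficit2}, \eqref{e:scales}, \eqref{e:grad} and \eqref{e:close} with the definition of $Y\geq0$:
\[
2(A-v)+C\eta\gamma\geq\sum_j\mathcal E(f_j)\geq Y\Bigl(\sum_j\norm{f_j}_q^q\Bigr)^{2/q}\geq Y(1-C\eta)\gamma .
\]
As $\eta$ is arbitrary, b) follows.
\end{proof}

\section{A divergence identity and the Heintze--Karcher inequality}

In this section $g$ is any K\"ahler metric with $\Ric\geq-2(n+1)g$, and $\psi\leq0$ solves $\Delta\psi=2n$. We decompose
\[
\nabla^2\psi=\mathrm{Id}+E+D,
\]
where $E$ commutes and $D$ anticommutes with $J$. Both are symmetric and trace free. The form $i\partial\bar\partial\psi$ is closed and has constant trace, hence it is coclosed. This means $\dv E=0$, and therefore $\dv D=\Ric(\nabla\psi)$. Thus
\begin{equation}\label{e:bochner}
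\dv(E\nabla\psi)=|E|^2,\qquad \dv(D\nabla\psi)=|D|^2+\Ric(\nabla\psi,\nabla\psi).
\end{equation}

Put $r=|\nabla\psi|$, $s=r^2$, $\xi=\nabla\psi/r$ and $m=\sqrt n$. Define
\[
\lambda(s)=s-(\sqrt s-m)_+^2,\qquad k(s)=\frac{4\lambda(s)}s-2\lambda'(s),
\]
\[
B=D+\lambda(s)\,(\xi\otimes\xi-J\xi\otimes J\xi).
\]
For $s\leq n$ we have $k=2$, and $B$ is the part of $\nabla^2\phi/(2\phi)$ which anticommutes with $J$, where $\phi=e^{2\psi}$. In particular $B$ is smooth at the critical points of $\psi$.

Lemma \ref{L:alpha} below provides a $C^1$ function $\alpha(\psi,s)\in(0,1]$, equal to $e^{2\psi}$ for $s\leq n$, such that
\begin{equation}\label{e:alpha}
\alpha(0,s)=1,\qquad \alpha_\psi+2(1-\lambda)\alpha_s=k\alpha,\qquad -\tfrac13\alpha\leq s\alpha_s\leq\tfrac32(1-\alpha).
\end{equation}
We consider the vector field
\[
U=\alpha\,B\nabla\psi+(2-\alpha)\,E\nabla\psi .
\]

\begin{prop}\label{P:div}
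We have $\dv U\geq0$. On the set $\{s<n\}$,
\begin{equation}\label{e:model}
\dv U=\phi|B|^2+(2-\phi)|E|^2+\phi\,\bigl(\Ric(\nabla\psi,\nabla\psi)+2(n+1)s\bigr).
\end{equation}
If $\psi$ and $\nabla\psi$ are bounded, then $|U|^2\leq C(1+\dv U)$.
\end{prop}

\begin{proof}
Let $b=\ip{B\xi}\xi$ and $e=\ip{E\xi}\xi$. Then $|D|^2=|B|^2-4\lambda b+2\lambda^2$, and
\begin{equation}\label{e:grads}
\nabla s=2(1-\lambda)\nabla\psi+2(B+E)\nabla\psi .
\end{equation}
Since $B\nabla\psi=D\nabla\psi+\lambda\nabla\psi$, formula \eqref{e:bochner} gives
\[
\dv(B\nabla\psi)=|B|^2-ks\,b+2s\lambda'e+Q+\mathcal R .
\]
Here $\mathcal R=\Ric(\nabla\psi,\nabla\psi)+2(n+1)s\geq0$, and
\[
Q=2\lambda^2+2n\lambda-2(n+1)s+2s\lambda'(1-\lambda).
\]
By \eqref{e:alpha} and \eqref{e:grads} we have $\nabla\alpha=k\alpha\nabla\psi+2\alpha_s(B+E)\nabla\psi$. Hence
\[
\ip{\nabla\alpha}{(B-E)\nabla\psi}=k\alpha s\,(b-e)+2s\alpha_s(|B\xi|^2-|E\xi|^2).
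\]
The terms linear in $b$ cancel, and we obtain
\begin{multline}\label{e:divU}
\dv U=\alpha|B|^2+(2-\alpha)|E|^2+2s\alpha_s(|B\xi|^2-|E\xi|^2)\\
+\alpha\,\bigl(Q-4(\lambda-s\lambda')e+\mathcal R\bigr).
\end{multline}
For $r\geq m$ we have $\lambda=2mr-m^2$ and $s\lambda'=mr$. Substitution gives, for all $r$,
\[
Q=2(n-1)\,r(r-m)_+,\qquad \lambda-s\lambda'=m(r-m)_+ .
\]
This proves \eqref{e:model}.

Next, $|BJ\xi|=|B\xi|$ implies $2|B\xi|^2\leq|B|^2$, and the same holds for $E$. The bounds in \eqref{e:alpha} then give
\begin{equation}\label{e:lower}
\dv U\geq\tfrac23\alpha|B|^2+\alpha\Bigl\{|E|^2-4m(r-m)_+e+2(n-1)r(r-m)_+\Bigr\}.
\end{equation}
The trace of $E$ on $\{\xi,J\xi\}^\perp$ is $-2e$, so $|E|^2\geq\frac{2n}{n-1}e^2$. The braces are thus bounded below by a quadratic polynomial in $e$ with discriminant
\[
16n(r-m)_+^2-16n\,r(r-m)_+\leq0 .
\]
Hence $\dv U\geq0$. The last assertion also follows from \eqref{e:lower}.
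\end{proof}

In Section 4 we need Theorem \ref{T:HK} for boundaries with small singular sets. We call a relatively compact open set $\Om$ \emph{almost smooth} if $\partial\Om=\Sigma\cup\mathcal S$, where
\begin{itemize}
\item $\Om$ is a smooth domain near each point of $\Sigma$, and $\Sigma$ has finite area;
\item $\mathcal S$ is closed and $\mathcal H^{2n-2}(\mathcal S)=0$;
\item no point of $\mathcal S$ is a nearest boundary point to a point of $\Om$.
\end{itemize}
We prove the theorem for such sets, assuming $H\geq h(\tau)$ on $\Sigma$.

\begin{proof}[Proof of Theorem \ref{T:HK}]
Let $\psi\in H^1_0(\Om)$ solve $\Delta\psi=2n$. Then $\psi<0$ in $\Om$, and $\psi$ is smooth up to $\Sigma$.

We first check that $\nabla\psi$ is bounded. Let $d$ be the distance to $\partial\Om$. Nearest points lie on $\Sigma$, where $H>0$, so the Riccati inequality gives $\Delta d\leq2(n+1)d$ weakly in $\Om$. For large $K$ and $K'$, the function $f=K'(1-e^{-Kd})$ satisfies $\Delta f\leq-2n$. Hence $|\psi|\leq f\leq Cd$, and interior estimates bound $|\nabla\psi|$.

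On $\Sigma$ we have $\alpha=1$ and $\nabla\psi=\sigma\nu$ with $\sigma>0$. Also $\nabla^2\psi(\nu,\nu)=2n-H\sigma$. Therefore
\[
\ip U\nu=\sigma\bigl(2n-1-H\sigma+\lambda(\sigma^2)\bigr).
\]
By Lemma \ref{L:bdry} below,
\begin{equation}\label{e:bdry}
\ip U\nu\leq F(\sigma)-(2n-1-\tau^2)(\sigma-\tau),
\end{equation}
where $F(\sigma)<0$ for $\sigma\neq\tau$ and $F(\tau)=0$.

Since $\mathcal H^{2n-2}(\mathcal S)=0$, there are Lipschitz functions $0\leq\chi_i\leq1$, vanishing near $\mathcal S$, with $\chi_i\to1$ off $\mathcal S$ and $\norm{\nabla\chi_i}_2\to0$. Applying the divergence theorem to $\chi_i\nabla\psi$ and passing to the limit, we get $\int_\Sigma\sigma=v$. Next,
\[
\int_\Om\chi_i^2\dv U=\int_\Sigma\chi_i^2\ip U\nu-2\int_\Om\chi_i\ip{\nabla\chi_i}U .
\]
By Proposition \ref{P:div} and \eqref{e:bdry}, the left-hand side stays bounded and the last term tends to zero. It follows that
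\[
0\leq\int_\Om\dv U-\int_\Sigma F(\sigma)\leq(2n-1-\tau^2)(\tau A-v).
\]
Since $\tau^2<n$, this proves \eqref{e:HK}.

Suppose that equality holds. Then $\sigma\equiv\tau$, and \eqref{e:model} gives $B=E=0$ on $\{s<n\}$. By \eqref{e:grads}, the function $P=e^{2\psi}(1-s)$ is locally constant on this set. Let $o$ be a minimum point of $\psi$ in a component $\Om_0$. Then $P(o)>0$, so $s<1$ wherever $P=P(o)$. The set $\{P=P(o)\}$ is thus both open and closed in $\Om_0$, and so $P\equiv1-\tau^2>0$.

Write $\tau=\tanh R$ and $e^\psi=\cosh\zeta/\cosh R$ with $0\leq\zeta<R$. Then $|\nabla\psi|=\tanh\zeta$, and $|\nabla\zeta|=1$ where $\zeta>0$. At every critical point $\nabla^2\psi=\mathrm{Id}$. The basins of these points under the descending gradient flow are open and cover $\Om_0$, so $o$ is the only one. Hence $\zeta$ is the distance from $o$, and $\Om_0=B_R(o)$.

Finally, let $V(\zeta)$ be the volume of $B_\zeta(o)$. Integrating $\Delta\psi=2n$ gives $2nV=V'\tanh\zeta$. Thus $V$ is a multiple of $\sinh^{2n}\zeta$, and the multiple is fixed by letting $\zeta\to0$.
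\end{proof}

Two elementary lemmas remain to be proved.

\begin{lemma}\label{L:alpha}
There is a $C^1$ function $\alpha$ on $\{\psi\leq0,\ s\geq0\}$, with values in $(0,1]$, which equals $e^{2\psi}$ for $s\leq n$ and satisfies \eqref{e:alpha}.
\end{lemma}

\begin{proof}
For $s>1$ define $s_*\in(1,s]$ and $\alpha$ by
\[
\int_{s_*}^s\frac{dz}{2(\lambda(z)-1)}=-\psi,\qquad \log\alpha=-\int_{s_*}^s\frac{k(z)\,dz}{2(\lambda(z)-1)} .
\]
The first integral diverges as $s_*\to1$, so $s_*$ is well defined. For $1<s\leq n$ we get $\alpha=e^{2\psi}$, and we use this formula for $s\leq1$ as well. Differentiation gives
\[
\frac{\alpha_\psi}\alpha=k(s_*),\qquad \frac{\alpha_s}\alpha=\frac{k(s_*)-k(s)}{2(\lambda(s)-1)} .
\]
This proves the differential equation in \eqref{e:alpha}.

It remains to bound $s\alpha_s$ for $s>n$. Let $x=m/\sqrt s$ and $y=\min\{1,m/\sqrt{s_*}\}$, so that $0<x\leq y\leq1$. Then
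\[
\lambda(s)=s\,x(2-x),\qquad k(s)=6x-4x^2>0,\qquad k(s_*)=6y-4y^2 .
\]
Consequently,
\[
\frac{s\alpha_s}\alpha=\frac\lambda{\lambda-1}\cdot\frac{(y-x)(3-2x-2y)}{x(2-x)},\qquad 1<\frac\lambda{\lambda-1}\leq2 .
\]
The numerator is concave in $y$ and vanishes at $y=x$. It is therefore at least $\min\{0,(1-x)(1-2x)\}\geq-\frac18$. It can be negative only for $x>\frac12$, where $x(2-x)>\frac34$. Hence $s\alpha_s\geq-\alpha/3$.

In the other direction, $3-2x-2y\leq\frac32(2-x)$ gives $s\alpha_s\leq3\alpha\,(y/x-1)$. For $s\geq n$ we have $sk/(2\lambda)=(3-2x)/(2-x)\geq1$, so the definition of $\alpha$ gives $1/\alpha\geq y^2/x^2$. Thus $1/\alpha-1\geq2(y/x-1)$, and $s\alpha_s\leq\frac32(1-\alpha)$.
\end{proof}

\begin{lemma}\label{L:bdry}
Let $0<\tau\leq\tau_n$. The function
\[
F(\sigma)=\sigma\bigl(2n-1-h(\tau)\sigma+\lambda(\sigma^2)\bigr)+(2n-1-\tau^2)(\sigma-\tau)
\]
vanishes at $\sigma=\tau$ and is negative for all other $\sigma\geq0$.
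\end{lemma}

\begin{proof}
Put $L=(2n-1)/\tau-\tau$. Then
\[
F(\sigma)=(\sigma-\tau)^2(\sigma-L)-\sigma(\sigma-m)_+^2 .
\]
The hypothesis gives $\tau<m\leq\frac12(\tau+L)<L$, so the claim is clear for $\sigma<L$. For $\sigma\geq L$ we have
\[
0\leq(\sigma-\tau)(\sigma-L)\leq\Bigl(\sigma-\frac{\tau+L}2\Bigr)^2\leq(\sigma-m)^2
\]
and $\sigma-\tau<\sigma$, whence $F(\sigma)<0$.
\end{proof}

\section{The best constant and the extremals}

We now prove Theorem \ref{T:main}. The passage from a mean curvature bound to an isoperimetric inequality through minimizing regions is classical, see for example \cite{Kl}. Here the comparison starts from infinite volume, and we use a weight to keep the regions from escaping to infinity.

The metric $g$ is bi-Lipschitz to a metric of bounded geometry \cite{CY}. Hence $A\geq c\,v^{1-1/(2n)}$ for small $v$, and balls of small radius have uniformly small volume. In particular, there is $v_0>0$ such that $A\geq v$ whenever $v\leq v_0$.

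We shall use the following standard facts, see \cite[Part III]{Ma} and \cite{Mo}. Suppose that $\Om$ has finite volume and perimeter, and that
\begin{equation}\label{e:almostmin}
A(\Om)\leq A(\Om_1)+K\Vol(\Om\triangle\Om_1)
\end{equation}
whenever $\Om\triangle\Om_1$ lies in a ball of radius $r_0$. Then $\Om$ has an open representative with the following properties.
\begin{itemize}
\item $\Vol(\Om\cap B_{r_0}(x))\geq c(M,K,r_0)>0$ for all $x\in\partial\Om$. In particular $\Om$ is bounded.
\item The boundary is of class $C^{1}$, with H\"older continuous normal, outside a closed set of dimension at most $2n-8$.
\item A boundary point touched by an interior ball is regular.
\end{itemize}
If, in addition, the weak mean curvature is the restriction of a smooth function on $M$, then the regular part is smooth. In that case $\Om$ is almost smooth.

\begin{proof}[Proof of Theorem \ref{T:main}]
For real $\kappa$ let
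\[
I_\kappa(v)=\bigl(v^2+\kappa v^{2-1/n}\bigr)_+^{1/2}.
\]
Where $I_\kappa>0$, put $\tau(v)=v/I_\kappa(v)$. A direct calculation gives
\begin{equation}\label{e:ode}
2n\,I_\kappa'(v)=h(\tau(v)).
\end{equation}
If $Y>0$, we take any $0<\kappa<Y$. If $Y=0$, we take any $\kappa<0$ so close to zero that $I_\kappa(v)>0$ and $\tau(v)<\tau_n$ for $v\geq v_0$. It suffices to prove $A\geq I_\kappa(v)$, since we can then let $\kappa\to Y$.

Suppose, on the contrary, that
\[
\mu=\inf\,\bigl(A-I_\kappa(v)\bigr)<0,
\]
the infimum being over sets of finite volume. For large $v$ we have $I_\kappa(v)\leq v+\frac\kappa2v^{1-1/n}$. By Theorem \ref{T:large} b), every set with $A<I_\kappa(v)$ has $v\leq v_1$. In particular $\mu$ is finite.

Choose smooth compactly supported functions $0\leq\chi_\eps\leq1$, with $|\nabla\chi_\eps|\leq\eps$ and $\chi_\eps\to1$ pointwise as $\eps\to0$. Put
\[
v_\eps(\Om)=2n\int_\Om\chi_\eps,\qquad \mu_\eps=\inf\,\bigl(A-I_\kappa(v_\eps)\bigr).
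\]
Since $I_\kappa$ is non-decreasing, $\mu_\eps\geq\mu$. By dominated convergence, $\mu_\eps\to\mu$. For small $\eps$, minimizing sequences have bounded volume and perimeter, and $v_\eps$ is continuous under local $L^1$ convergence. Hence $\mu_\eps$ is attained by some set $\Om_\eps$. For these sets,
\[
I_\kappa(v_\eps)\geq|\mu_\eps|,\qquad 0\leq I_\kappa(v)-I_\kappa(v_\eps)\leq\mu_\eps-\mu .
\]
The function $I_\kappa$ is strictly increasing where it is positive. Thus, along a subsequence, $v(\Om_\eps)$ and $v_\eps(\Om_\eps)$ have a common limit $v_*$, and
\[
I_\kappa(v_*)>0,\qquad A(\Om_\eps)\to I_\kappa(v_*)+\mu .
\]
Let $\tau_*=\tau(v_*)$. If $\kappa>0$, then $\tau_*<1$. If $\kappa<0$, then $A(\Om_\eps)<v(\Om_\eps)$, so $v_*\geq v_0$. In both cases $\tau_*<\tau_n$.

As $I_\kappa$ is smooth near $v_*$, the sets $\Om_\eps$ satisfy \eqref{e:almostmin} with $K$ and $r_0$ independent of $\eps$. The first variation formula and \eqref{e:ode} give
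\[
H=h(\tau(v_\eps))\,\chi_\eps
\]
on the regular part of the boundary. Thus $\Om_\eps$ is almost smooth. We know that $\int_{\Om_\eps}(1-\chi_\eps)\to0$. Together with the density bound and $|\nabla\chi_\eps|\leq\eps$, this shows that $\chi_\eps\to1$ uniformly on $\partial\Om_\eps$. Hence $H\to h(\tau_*)$ uniformly.

The function $h$ is strictly decreasing on $(0,\tau_n]$. For any $\tau\in(\tau_*,\tau_n]$ and small $\eps$, Theorem \ref{T:HK} therefore gives $v(\Om_\eps)\leq\tau A(\Om_\eps)$. Letting $\eps\to0$ and then $\tau\to\tau_*$, we obtain
\[
v_*\leq\tau_*\,(I_\kappa(v_*)+\mu)=v_*+\tau_*\mu<v_* .
\]
This contradiction proves \eqref{e:main}.

Along the domains of Theorem \ref{T:large} a), the quotient $(A^2-v^2)/v^{2-1/n}$ tends to $\mathcal E(u)/\norm u_q^2$. The infimum in \eqref{e:Y} may be taken over smooth positive $u$, so the constant $Y$ is the best possible.

Suppose now that equality holds for a set $\Om$ of positive volume. Then $\Om$ minimizes $A-I_Y(v)$. As above, it is almost smooth, with $H=h(\tau)$, where $\tau=v/I_Y(v)=v/A\leq1$. Thus equality holds in \eqref{e:HK}. It follows that $\tau=\tanh R$ and that $\Om$ consists of $j\geq1$ balls, with $v=j\,|S^{2n-1}|\sinh^{2n}R$. Hence
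\[
Y=v^{1/n}(\tau^{-2}-1)=j^{1/n}Y_0 .
\]
Theorem \ref{T:volume} below, whose proof uses only the inequality \eqref{e:main}, now gives $j=1$ and $M=\CH$. Conversely, balls in $\CH$ give equality.
\end{proof}

\section{Some consequences}

In this section $(M,g)$ is an ACH K\"ahler manifold with $\Ric\geq-2(n+1)g$. The first result is the K\"ahler counterpart of the theorem of Hijazi, Montiel and Raulot \cite{HMR}.

\begin{thrm}
The Cheeger constant $\inf A/\Vol$ of $M$ equals $2n$ if $Y\geq0$, and it is smaller than $2n$ if $Y<0$.
\end{thrm}

\begin{proof}
The domains of Theorem \ref{T:large} a) have $A/v\to1$. If $Y<0$, they can be chosen with $A<v$. If $Y\geq0$, then \eqref{e:main} gives $A\geq v$ for all sets.
\end{proof}

For $Y\geq0$, Cheeger's inequality turns this into the lower bound $n^2$ for the bottom of the spectrum, which is the question studied in \cite{LW}. The next result corresponds to the relative volume inequality of Li, Qing and Shi \cite{LQS}.

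\begin{thrm}\label{T:volume}
Suppose $Y\geq0$, and let $V_0(R)$ be the volume of a ball of radius $R$ in $\CH$. For all $x\in M$ and $R>0$,
\begin{equation}\label{e:volume}
\Vol(B_R(x))\geq(Y/Y_0)^n\,V_0(R).
\end{equation}
In particular $Y\leq Y_0$, and $Y=Y_0$ only if $M$ is holomorphically isometric to $\CH$.
\end{thrm}

\begin{proof}
Let $z(R)=v(B_R(x))^{1/(2n)}$. The coarea formula and \eqref{e:main} give $z'\geq\sqrt{z^2+Y}$ almost everywhere. Hence $z\geq\sqrt Y\sinh R$, which is \eqref{e:volume}. Letting $R\to0$ gives $Y\leq Y_0$.

Suppose $Y=Y_0$. In real dimension $N$, with $S$ the scalar curvature, Gray's formula \cite{G} for the ratio of $\Vol(B_R(x))$ to the Euclidean volume reads
\[
1-\frac{S}{6(N+2)}R^2+\frac{-3|\mathrm{Rm}|^2+8|\Ric|^2+5S^2-18\Delta S}{360(N+2)(N+4)}R^4+O(R^6).
\]
We compare it with the same expansion in $\CH$. The $R^2$ term shows that $S$ does not exceed its model value, so the Ricci bound forces $\Ric=-2(n+1)g$. The $R^4$ term then shows that $|\mathrm{Rm}|$ does not exceed its model value. The curvature tensor of a K\"ahler--Einstein metric is the orthogonal sum of the model tensor and the Bochner tensor, so the latter vanishes. Thus $M=\CH/\Gamma$. If $\Gamma$ were non-trivial, large balls would have volume less than $V_0(R)$, contrary to \eqref{e:volume}.
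\end{proof}

\begin{rmrk}
Let $Y>0$ and $\Theta=(Y/Y_0)^n$. Since $I_Y(v)=\Theta\,I_{Y_0}(v/\Theta)$, the usual symmetrization argument applies. For example, the first Dirichlet eigenvalue of a bounded domain $\Om\subset M$ is at least that of the ball of volume $\Vol(\Om)/\Theta$ in $\CH$. We do not determine the isoperimetric constant when $Y<0$.
\end{rmrk}

\end{document}
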